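\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\let\phi\varphi
\let\epsilon\varepsilon
\let\wt\widetilde
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\K{\mathbb K}
\def\cO{\mathcal O}
\def\cL{\mathcal L}
\def\cD{\mathcal D}
\def\cZ{\mathcal Z}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mult}{mult}

\newtheorem{statement}{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\title{The Center of the Feigin--Odesskii\\ Elliptic Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

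\begin{document}
\sloppy
\maketitle

\begin{abstract}
We determine the center of the elliptic algebra $Q_{n,k}(E,\eta)$ attached to a Belavin $R$-matrix, for all $n$ and $k$ and with no genericity assumption on $E$ or $\eta$. If $\eta$ has infinite order, the center is a polynomial ring in $\gcd(n,k+1)$ generators. If $\eta$ has finite order, it is the ring of invariants of a finite abelian group acting on an explicit complete intersection. Both results rest on a presentation of $Q_{n,k}(E,\eta)$ by exchange relations for an $L$-operator between two Belavin $R$-matrices.
\end{abstract}

\section*{Introduction}

The subject of this paper is the family $Q_{n,k}(E,\eta)$ of elliptic algebras of Feigin and Odesskii \cite{OF89}. Here $E=\C/(\Z+\Z\tau)$, the integers $n>k\ge1$ are coprime, and $\eta\in E$ satisfies $n\eta\ne0$. The algebra has generators $x_i$, $i\in\Z/n\Z$, and relations
\begin{equation}\label{FO}
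\sum_{r\in\Z/n\Z}\frac{\theta_{j-i+r(k-1)}(0)}{\theta_{kr}(\eta)\,\theta_{j-i-r}(-\eta)}\,x_{j-r}x_{i+r}=0,
\end{equation}
where the $\theta_\alpha$ are the theta functions of order $n$ from \cite[Sec.~1.1]{Od}. The coefficients are those of the Belavin $R$-matrix \cite{Be} at a point where it degenerates. They are obtained by putting $v=u-\eta$ in the relations of the Zamolodchikov algebra $Z_{n,k}$ of~\cite{Od}. (At the excluded points $n\eta=0$, a limit of \eqref{FO} defines a twist of the polynomial ring \cite{CKS1}.)

Put
$$
c=\gcd(n,k+1),\qquad m=n/c.
$$
Among the main properties of these algebras, Feigin and Odesskii list the following: for generic $\eta$, the center is a polynomial ring in $c$ generators of degree $m$ \cite[Introduction, (c)]{FO}. We know of no published proof for general $k$. Moreover, a deformation argument starting from $\eta=0$ gives no upper bound for the center at a prescribed $\eta$. The obstacle is the one pointed out in \cite{Od}: there is no Cartan subalgebra, and hence no Harish-Chandra homomorphism.

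The centers of $Q_{3,1}$ and $Q_{4,1}$ are known \cite{ATV,LS,ST}. Points of finite order were studied in \cite{OF95}, where the analogy with quantum groups at roots of unity and the finiteness over the center appear (see the summary in \cite{Surv}). For $k=1$ and odd $n$, the generators of the center at such points and the form of the relation between them go back to that paper (see \cite{DL}). For $k=1$, finiteness over the center is proved in \cite{TV}.

We first show that every $Q_{n,k}(E,\eta)$ is an algebra of $L$-operators. There are stable bundles $A$ and $B$ of rank $m$ on $E$, with $\deg B-\deg A=c$, such that the space of generators is dual to $\Hom(A,B)$. If $L(w)\colon A_w\to B_w$ is the universal morphism, then the relations become
$$
r_B(w,w')\,L(w)L(w')=L(w')L(w)\,r_A(w,w').
$$
Here $r_A$ and $r_B$ are Belavin $R$-matrices for $m$-dimensional spaces, which in general belong to different roots of unity. The quantum determinant $D(w)$ of $L$ is a section of a line bundle $\cD$ of degree $c$. It has $c$ coefficients $D_1,\dots,D_c$, each of degree $m$. The center is then described as follows.

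\smallskip
{\itshape Let $\eta$ be any point of infinite order. Then the center of $Q_{n,k}(E,\eta)$ is the polynomial ring $\C[D_1,\dots,D_c]$. The algebra is a free module over its center, and the center of its division ring of fractions is $\C(D_1,\dots,D_c)$.

\smallskip
Let $\eta$ be a point of finite order. Let $N$ be the order of $n\eta$ and $hN$ the order of $c\eta$. There are stable bundles $\bar A$, $\bar B$ on $E/\langle n\eta\rangle$, with the same ranks and degrees as $A$, $B$, such that the center is $\C[\cZ]^G$, where
$$
\cZ=\Bigl\{(f,d)\in\Hom(\bar A,\bar B)\times H^0(E,\cD);\ \det f(w)=\prod_{j=0}^{N-1}d(w+jn\eta)\Bigr\}
$$
and the group $G=(\Z/h\Z)^2$ acts linearly on $f$.}
\smallskip

The coordinates of $f$ have degree $N$, and those of $d$ are the $D_i$. If $h=1$, for example if the order of $\eta$ is prime to $n$, then the center has $n+c$ generators and $c$ relations, and the algebra is Azumaya over the smooth locus of $\cZ$. We prove the second statement in positive characteristic as well, and we deduce the first from it by reduction modulo primes.

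Several ingredients have known origins. The description of $R$-matrices by stable bundles is due to Polishchuk \cite{Po}. The identity in Proposition~\ref{three} is a three-term form of identity (2) of \cite{Od}, and the chains used below are a geometric form of the continued fractions of that paper. For $B=A\otimes\cO(x)$, the $L$-operator is that of Sklyanin and Cherednik \cite{Sk,Ch}; for the classical picture, see \cite{HM}. The quantum determinant is obtained by fusion \cite{KS}. The matrix $f$ is an elliptic analog of Tarasov's averaged monodromy matrix \cite{Ta}, and $\cZ$ has the same shape as the spectrum of the center of a quantum group at a root of unity \cite{DKP}.

The paper is arranged as follows.

In Sec.~1, we recall stable bundles and study the determinant map on $\Hom(A,B)$.

In Sec.~2, we define the $R$-matrix and obtain the presentation by $L$-operators.

In Sec.~3, we compute Hilbert series and prove the Koszul property. Over $\C$ this is done in \cite{CKS2} for $\eta$ of infinite order, and in \cite{TV} for $k=1$. We need it at points of finite order in positive characteristic.

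In Secs.~4 and~5, we construct the quantum determinant and the averaged $L$-operator.

In Secs.~6 and~7, we find the center at points of finite and of infinite order. The main results are Propositions~\ref{finite} and~\ref{infinite}; they apply to $Q_{n,k}(E,\eta)$ by Proposition~\ref{model}.

\section{Stable Bundles on an Elliptic Curve}

Unless stated otherwise, $E$ is an elliptic curve over an algebraically closed field $\K$ of characteristic different from 2 and~3. We fix an invariant differential, use it for all residues, and identify $E$ with $\Pic^0E\subset K_0(E)$.

\subsection{Stable objects}

The facts in this subsection are standard \cite{At,Oda,Pbook}. A \emph{stable object} of $D^b(E)$ is a shift of a stable bundle or of a skyscraper sheaf $\cO_x$. Its \emph{type} consists of the shift, the rank, and the degree. The objects of one type have a universal family and form a torsor under $E$: we write $X+u$ for the object of class $[X]+u$. Thus $\cO_x+u=\cO_{x+u}$ and $A[1]+u=(A-u)[1]$. All $\Ext$ groups between distinct objects of one type vanish.

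We write $X<Y$ if $\dim\Hom(X,Y)=\chi(X,Y)>0$. For bundles, this means that the slope increases. The spherical twists in $\cO$ and $\cO_0$ generate a group of autoequivalences that preserves stability and commutes with $X\mapsto X+u$. It is transitive on types, and also on pairs of types $X<Y$ with $\chi(X,Y)=1$. In particular, any given object can be made a skyscraper. The objects less than $\cO_w$ are the stable bundles $B$, and those greater than $\cO_w$ are the shifted stable bundles $A[1]$. By Serre duality,
\begin{equation}\label{serre}
\Hom(B,\cO_w)=B_w^*,\quad \Hom(\cO_w,A[1])=A_w,\quad \Hom(B,A[1])=\Hom(A,B)^*.
\end{equation}
The composite of $\beta\in B_w^*$ and $\alpha\in A_w$ is the functional $f\mapsto\beta(f_w\alpha)$.

Let $X<Y$. If $\chi(X,Y)>1$, there is a $W$ with $X<W<Y$ such that $\chi(X,W)$ and $\chi(W,Y)$ are less than $\chi(X,Y)$. Hence $X$ and $Y$ can be joined by a \emph{chain} $X=W^0<\dots<W^l=Y$ with $\chi(W^i,W^{i+1})=1$, passing through any prescribed intermediate type. A nonzero map between objects with $\chi=1$ is unique up to a scalar and will be called a \emph{link}.

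Let $A$ be a stable bundle of rank at least 2. Its rank and degree are uniquely the sum of those of two types of bundles $A'<A''$ with $\chi(A',A'')=1$. For each $A'$ of the first type, the links form a nonsplit exact sequence
$$
0\to A'\xrightarrow{\ \iota\ }A\xrightarrow{\ \pi\ }A''\to0 .
$$
Every link between bundles is a map of line bundles, a map $\iota$, or a map $\pi$.

Suppose that $m=\rk A$ is invertible in $\K$. For every line bundle $\xi$ with $\xi^m\cong\cO$, there is an isomorphism $A\otimes\xi\to A$. The resulting \emph{Heisenberg operators} on a fiber $A_w$ span $\End A_w$, and those with $\xi\not\cong\cO$ have trace zero.

\subsection{The determinant map}

Let $A$ and $B$ be stable bundles of the same rank $m$, invertible in $\K$, and let $\deg B-\deg A=c>0$. The space $H=\Hom(A,B)$ has dimension $mc$, and $\det$ maps it to the $c$-dimensional space $H^0(\det B\otimes\det A^{-1})$. Let $H^s\subset H$ be the closed set of maps that have corank at least 2 at some point.

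\begin{statement}\label{det}
The map $\det$ is flat and surjective, and it is smooth outside $H^s$. The codimension of $H^s$ is at least $2$. If $c\ge2m$, it is at least $3$.
\end{statement}

\begin{proof}
Let $p$ be a connected \'etale cyclic cover of $E$ of degree $m$. Then $A=p_*\ell_1$ and $B=p_*\ell_2$ for some line bundles $\ell_1,\ell_2$ \cite{Oda}. The $c$-dimensional subspace $\Hom(\ell_1,\ell_2)\subset H$ meets the cone $\det^{-1}(0)$ only at zero. So the components of $\det$ form a regular sequence, which gives flatness and surjectivity.

Fix $f\in H$. Let $\cH$ be the bundle of maps from $A$ to $B$, and let $\cK\subset\cH$ be the image of $\mathfrak{sl}(A)\oplus\mathfrak{sl}(B)$ under $(a,b)\mapsto fa+bf$. The bundles $\mathfrak{sl}(A)$ and $\mathfrak{sl}(B)$ have no cohomology. Hence $H^1(\cK)=0$, and $H\to H^0(\cH/\cK)$ is surjective. Where $f_w$ is degenerate, the fiber of $\cH/\cK$ is $\Hom(\ker f_w,\coker f_w)$. Where $f_w$ has corank at most 1, the differential of the determinant identifies $\cH/\cK$ with $\det B\otimes\det A^{-1}$. This proves smoothness outside $H^s$.

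Suppose that $f$ has generic corank $j\ge2$. Let $K$ be its kernel and $C$ its cokernel modulo torsion. Then $K^*\otimes C$ is $\cH/\cK$ modulo torsion, so $H$ maps onto $\Hom(K,C)$. By stability $\deg C>\deg K$, so this space has dimension at least $j$. The map kills the tangent space to the locus of generic corank $j$. That locus therefore has codimension at least~$j$.

Suppose that $f$ has generic corank at most 1 and corank $i\ge2$ at $w$. Then $\cH/\cK$ is the sum of a line bundle and a torsion sheaf. So the image of $H$ in its fiber at $w$ has dimension at least $i^2-1\ge3$. It follows that such pairs $(f,w)$ have codimension at least 3 in $H\times E$, and such $f$ have codimension at least 2 in $H$.

If $c\ge2m$, each evaluation $H\to\Hom(A_w,B_w)$ is surjective. Matrices of corank at least 2 have codimension 4, which gives the last assertion.
\end{proof}

\section{Belavin $R$-Matrices and $L$-Operators}

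\subsection{The operator $r$}

Let $X_1\ne X_2$ be objects of one type and $Y_1\ne Y_2$ objects of a greater type. Following \cite{Po}, we define
$$
r\colon\Hom(X_1,Y_1)\otimes\Hom(X_2,Y_2)\to\Hom(X_2,Y_1)\otimes\Hom(X_1,Y_2)
$$
by the following condition: $r$ is rational in $X_1$, its only pole is a simple pole at $X_1=X_2$, and the residue is the identity. To see that $r$ exists and is unique, take $X_i=\cO_{w_i}$ and $Y_i=A_i[1]$. Then
$$
r=r(w_1,w_2)\colon A_{1,w_1}\otimes A_{2,w_2}\to A_{1,w_2}\otimes A_{2,w_1},
$$
and the residue map
\begin{equation}\label{res}
\Hom(A_1,A_2\otimes\cO(w_2))\to\Hom(A_{1,w_2},A_{2,w_2})
\end{equation}
is bijective. The operator $r(w_1,w_2)$ is unchanged if both bundles are tensored by one line bundle. If $\chi(X_1,Y_1)=1$, the $A_i$ are line bundles, and Abel's theorem gives
\begin{equation}\label{zero}
r=0\quad\text{if and only if}\quad X_1-X_2=Y_1-Y_2 .
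\end{equation}

\begin{statement}\label{three}
As a function of $Y_1-Y_2$, the operator $r$ has a simple pole at zero, and the residue is minus the flip. If $X_i<W_i<Y_i$, where $W_1\ne W_2$ are of one type, then
\begin{equation}\label{leib}
r(\alpha_1\beta_1\otimes\alpha_2\beta_2)=(\alpha_1\otimes\alpha_2)\circ r(\beta_1\otimes\beta_2)+r(\alpha_1\otimes\alpha_2)\circ(\beta_2\otimes\beta_1)
\end{equation}
for all $\beta_i\in\Hom(X_i,W_i)$ and $\alpha_i\in\Hom(W_i,Y_i)$.
\end{statement}

\begin{proof}
For $A_1=A_2$, the kernel of \eqref{res} is spanned by the identity, and the cokernel $\Ext^1(A_1,A_1)$ is given by the trace. The derivative of \eqref{res} in $A_2$ maps the kernel onto the cokernel, because it is the Kodaira--Spencer map of a universal family. Hence $r$ has a simple pole at $Y_1=Y_2$, with residue $\epsilon_{XY}$ times the flip and $\epsilon_{XY}\ne0$. This scalar is a regular function on a complete variety, so it depends only on the types.

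Let $\Xi$ be the right-hand side of \eqref{leib} with the second term multiplied by $-\epsilon_{XW}$. The poles of the two terms at $W_1=W_2$ cancel, so $\Xi$ is regular in $(W_1,W_2)$. Make the $W_i$ skyscrapers. By \eqref{serre} and the K\"unneth formula, $\Xi=\tilde r(\alpha_1\beta_1\otimes\alpha_2\beta_2)$ for a unique operator $\tilde r$ independent of the $W_i$. As a function of $X_1$, only the first term of $\Xi$ has a pole, and we see that $\tilde r$ satisfies the condition defining $r$. Thus $\tilde r=r$.

The residues at $Y_1=Y_2$ now give $\epsilon_{XY}=-\epsilon_{XW}\epsilon_{WY}$. All pairs with $\chi=1$ have the same constant, and there are triples in which all three pairs have $\chi=1$. So this constant is $-1$. Induction on $\chi(X,Y)$ gives $\epsilon_{XY}=-1$ in general.
\end{proof}

\subsection{Progressions}

Fix $\mu\in E$, $\mu\ne0$, and write $w_j=w+j\mu$ from now on. A \emph{progression} $A$ is a sequence of stable bundles $A_j=A_0+j\mu$, $j\in\Z$. The operator $r=r_A$ acts on two adjacent factors in a tensor product of fibers of $A_0,A_1,\dots$, and it exchanges the two points. If the rank is at least 2, a choice of $A'_0$ determines progressions $A'$, $A''$ and exact sequences
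\begin{equation}\label{farey}
0\to A'_a\xrightarrow{\ \iota\ }A_{a+b}\xrightarrow{\ \pi\ }A''_b\to0,\qquad a,b\in\Z .
\end{equation}

\begin{statement}\label{ybe}
\textup{(a)} If $A<B$ are progressions with $\chi=1$, the links $A_j\to B_j$ intertwine $r_A$ and $r_B$.

\textup{(b)} For $\alpha\in A'_{a,w}$ and $v\in A_{a+b+1,w'}$,
$$
(\pi\otimes1)\,r(\iota\alpha\otimes v)=\kappa\,\pi v\otimes\iota\alpha ,
$$
where both maps $\pi$ take values in $A''_b$ and $\kappa$ is a nonzero constant.

\textup{(c)} We have $r(w',w)r(w,w')=\wp(\mu)-\wp(w-w')$, and $r$ satisfies the Yang--Baxter equation in braid form.
\end{statement}

\begin{proof}
Part (a) follows from \eqref{zero} and \eqref{leib}.

(b) The left-hand side has no pole at $w=w'$, since $\pi\iota=0$ on $A_{a+b}$. By the K\"unneth formula it has the stated form. Suppose that $\kappa=0$. Then $(\pi\otimes1)r$ factors through $\pi\otimes1$. So every linear map $A''_{b,w'}\to A_{a+b+1,w'}$ is the residue of a map $A''_b\to A_{a+b+1}\otimes\cO(w')$. This is impossible, because the space of the latter maps has dimension $\rk A''\rk A-1$.

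(c) Expansion at $w=w'$ shows that $r(w',w)r(w,w')+\wp(w-w')$ is a regular endomorphism of $A_j\boxtimes A_{j+1}$, hence a constant. By (a), the constant is the same for $A$ and $A'$. For line bundles it is $\wp(\mu)$, by \eqref{zero}.

Consider the two products of three operators $r$ that reverse points $u_1,u_2,u_3$. As a function of $u_1$, their difference is a rational map $A_0\to A_2$ with coefficients in a fixed vector space. The residues at $u_1=u_2$ agree trivially, and those at $u_1=u_3$ agree by the identity just proved. So the difference is regular, and it vanishes if $2\mu\ne0$. The remaining case follows by continuity.
\end{proof}

Thus every permutation of distinct points defines an operator, by means of any reduced word. Let $\rho_{a,b}$ be the operator that moves the last $b$ points in front of the first $a$. It commutes with the operators $r$ inside each of the two blocks. Let $\alpha$ be a tensor of fibers of $A'_0,\dots,A'_{a-1}$, and $v$ a tensor of fibers of $A_a,\dots,A_{a+b-1}$. Moving the $b$ points one at a time and applying (b), we obtain
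\begin{equation}\label{cross}
(\pi\otimes1)\,\rho_{a,b}(\iota\alpha\otimes v)=\kappa\,\pi v\otimes\iota\alpha,\qquad\kappa\ne0 .
\end{equation}
Here $\pi$ acts on $b$ factors and takes values in $A''_0,\dots,A''_{b-1}$.

\subsection{The algebras $Q(A,B)$}

Let $X_j=X_0+j\mu$ and $Y_j=Y_0-j\mu$, where $X_0<Y_0$. We call the first sequence \emph{ascending} and the second \emph{descending}. Put $V_j=\Hom(X_j,Y_j)$, and let $R_j\subset V_j\otimes V_{j+1}$ be the image of
$$
r\colon\Hom(X_{j+1},Y_j)\otimes\Hom(X_j,Y_{j+1})\to V_j\otimes V_{j+1}.
$$
Let $S_d(X,Y)$ be the quotient of $V_0\otimes\dots\otimes V_{d-1}$ by the relations $R_j$. We shall use two descriptions of these spaces.

In the first, $X_j=\cO_{w_j}$ and $Y_j=A_j[1]$ for a progression $A$. Then $V_j=A_{j,w_j}$, and $R_j$ is the image of $r(w_{j+1},w_j)$. We write $S_d(A)_w$, or simply $S_d(A)$.

In the second, an intermediate type consists of skyscrapers. Then $X_j=B_j$ and $Y_j=A_j[1]$ for two progressions, and $V_j=\Hom(A_j,B_j)^*$. Let $L_j(w)\in\Hom(A_{j,w},B_{j,w})\otimes V_j$ be the universal morphism. By the first assertion of Proposition~\ref{three}, the operator $r$ for the pair of types $B<\cO_w$ is minus the transpose of $r_B$, up to the order of the factors. So \eqref{leib} says that $R_j$ is spanned by the matrix entries of the relations
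\begin{equation}\label{RLL}
r_B(w,w')\,L_j(w)L_{j+1}(w')=L_j(w')L_{j+1}(w)\,r_A(w,w').
\end{equation}

\begin{definition}
Let $A$ and $B$ be stable bundles of rank $m$ with $\deg B-\deg A=c>0$. Let $P\in\Pic^0E$ satisfy $\mu=mP\ne0$. Put $A_j=A\otimes P^j$ and $B_j=B\otimes P^j$, so that all the $L_j$ are identified with one operator $L$. We denote by $Q(A,B)=Q(A,B;P)$ the graded algebra generated by $\Hom(A,B)^*$ with relations \eqref{RLL}. It has $n=mc$ generators.
\end{definition}

\begin{statement}\label{model}
Let $\K=\C$, $c=\gcd(n,k+1)$, and $m=n/c$. Then $Q_{n,k}(E,\eta)\cong Q(A,B;c\eta)$ for some stable bundles $A$, $B$ of rank $m$ with $\deg B-\deg A=c$.
\end{statement}

\begin{proof}
Lift $\eta$ to $\C$ and put $\mathbf e(z)=e^{2\pi iz}$. On the span $V$ of the $x_j$, define $Sx_j=\mathbf e(j/n)x_j$ and $Tx_j=x_{j+1}$. Let
$$
R(z)(x_i\otimes x_j)=\sum_r\frac{\theta_{j-i+r(k-1)}(\eta-z)}{\theta_{kr}(\eta)\,\theta_{j-i-r}(-z)}\,x_{j-r}\otimes x_{i+r}.
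$$
The relations \eqref{FO} span the image of $R(\eta)$. The poles of $R$ are simple and lie in $\frac1n(\Z+\Z\tau)$, and the residue at zero is a nonzero scalar. The transformation rules for the $\theta_\alpha$ give
\begin{align*}
R(z+1/n)&=(1\otimes S^{-k})\,R(z)\,(S^k\otimes1),\\
R(z+\tau/n)&=\mathbf e(\eta)\,(1\otimes T^{-1})\,R(z)\,(T\otimes1).
\end{align*}
Let $\mathcal V_j$ be the bundle whose sections are the $V$-valued functions with
$$
f(w+1)=S^{-k}f(w),\qquad f(w+\tau)=\mathbf e(j\eta+kw/n)\,T^{-1}f(w).
$$
It has rank $n$ and degree $-k$. Its bundle of endomorphisms is the sum of $n^2$ distinct torsion line bundles, so it is simple and hence stable. The $\mathcal V_j$ form a progression with $\mu=n\eta$. The formulas above show that $R((w-w')/n)$ is a constant multiple of $r_{\mathcal V}(w,w')$.

Put $X_j=\cO_{jn\eta}$ and $Y_j=\mathcal V_j[1]$. Let $g$ be the direct image under translation by $n\eta$, followed by tensoring with the line bundle $(k+1)\eta$. The substitution $f(w)\mapsto f(w-n\eta)$ shows that $g$ takes $X_j,Y_j$ to $X_{j+1},Y_{j+1}$, and that it acts by a scalar on $V_j=V$. Therefore $Q_{n,k}(E,\eta)=\bigoplus_dS_d(X,Y)$, with the spaces $V_j$ identified by means of $g$.

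The class $[X_0]+[Y_0]$ has rank $-n$ and degree $k+1$. Numerically it is $c[W]$, where $W$ is stable and $X_0<W<Y_0$. We have $\chi(X_0,W)=\chi(W,Y_0)=m$. On $K_0(E)$ the functor $g$ acts by
$$
v\mapsto v+\bigl((k+1)\rk v+n\deg v\bigr)\eta=v+\chi(v,W)\,c\eta .
$$
Now make $W$ a skyscraper. Then $X_0=B$ and $Y_0=A[1]$, with the stated ranks and degrees. The functor $g$ fixes all skyscrapers, so it is tensoring with a line bundle. By the last formula, this line bundle is $c\eta$.
\end{proof}

\begin{remark}
For progressions of line bundles we have $r_A=r_B$, and \eqref{RLL} becomes $L(w)L(w')=L(w')L(w)$. In particular, for $m=1$ the algebra is a polynomial ring and our results are trivial.
\end{remark}

\section{Hilbert Series and Symmetrizers}

Let $A$ be a progression of rank $\nu$, and let $N$ be the order of $\mu$, $2\le N\le\infty$. For $d\le N$, let $\Sigma_d$ be the operator that reverses the points $w_0,\dots,w_{d-1}$. By Proposition~\ref{ybe}(c), the operator $r(w_j,w_{j+1})$ kills $R_j$. Hence $\Sigma_d$ is defined on $S_d(A)$.

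For $\nu\ge2$, let $I^a\subset S_d(A)$ be the image of the tensors whose first $a$ factors lie in $A'_0,\dots,A'_{a-1}$.

\begin{statement}\label{pbw}
We have $\dim S_d(A)=\binom{\nu+d-1}{d}$ and
\begin{equation}\label{gr}
I^a/I^{a+1}\cong S_a(A')_w\otimes S_b(A'')_{w_a},\qquad a+b=d .
\end{equation}
The operator $\Sigma_d$ is injective on $S_d(A)$ for $d<N$. For $d=N$, its kernel has dimension at most $\nu$.
\end{statement}

\begin{proof}
Let $\nu=1$. By \eqref{zero}, $R_j=0$, and $\Sigma_d$ is a product of scalars that vanishes exactly when $d=N$.

Let $\nu\ge2$. By Proposition~\ref{ybe}(a), the maps $\pi\colon A_{a+j}\to A''_j$ send the relations of $A$ onto those of $A''$. Their kernels are all equal to $A'_a$. By Proposition~\ref{ybe}(b), a tensor with a factor in $A'_a$ is congruent, modulo the relations, to a tensor whose preceding factor lies in $A'_a$. Such a factor can therefore be moved to position $a$. This gives a surjection from the right-hand side of \eqref{gr} to the left-hand side. By induction on $\nu$, we get $\dim S_d(A)\le\binom{\nu+d-1}d$.

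Write $\Sigma_d=\rho_{a,b}(\Sigma_a\otimes\Sigma_b)$. By \eqref{cross},
$$
(\pi\otimes1)\,\Sigma_d(\iota\alpha\otimes v)=\kappa\,\Sigma_b(\pi v)\otimes\iota\Sigma_a(\alpha).
$$
By induction, if $a,b<N$, an element of $I^a$ killed by $\Sigma_d$ lies in $I^{a+1}$. This proves injectivity for $d<N$. For $d=N$, only $a=0$ and $a=N$ contribute to the kernel, and they contribute at most $\rk A''$ and $\rk A'$.

For $d<N$, the same formula shows that our surjections are bijective. So the dimension formula holds for generic $\mu$. The dimension of a cokernel cannot drop under specialization, so it holds for all $\mu\ne0$. This implies \eqref{gr} for all $\mu\ne0$.
\end{proof}

Let $\Lambda^d(A)_w\subset V_0\otimes\dots\otimes V_{d-1}$ be the intersection of the $d-1$ subspaces of relations.

\begin{statement}\label{koszul}
We have $\dim\Lambda^d(A)_w=\binom\nu d$. As $w$ varies, $\Lambda^\nu(A)$ is a line bundle of degree $\deg A_0$. The algebras $Q(A,B)$ are Koszul, with Hilbert series $(1-z)^{-n}$ and global dimension $n$.
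\end{statement}

\begin{proof}
We adapt Priddy's argument \cite{Pr}. To each word of length $j$ in the letters $1,\dots,\nu$ we attach a complete flag of subbundles in $A_j$, by induction on $\nu$. Call a letter \emph{small} if it is at most $\rk A'$, and \emph{large} otherwise. If the word has $a$ small and $b$ large letters, its two subwords give flags in $A'_a$ and $A''_b$. We combine them using \eqref{farey}. The degree of the $i$th quotient of the flag depends only on $i$.

Choose bases of the fibers adapted to these flags. To a word $i_0\dots i_{d-1}$ assign the tensor whose $j$th factor is the $i_j$th vector of the basis attached to $i_0\dots i_{j-1}$. These tensors form a basis of $V_0\otimes\dots\otimes V_{d-1}$. The \emph{leading word} of a tensor is the lexicographically largest word occurring in it.

We claim that, after any prefix of length $j$ and for any $i'>i$, the space $R_j$ contains a tensor with leading word $i'i$. If both letters are small, use induction and Proposition~\ref{ybe}(a). If only $i$ is small, use Proposition~\ref{ybe}(b). If both are large, lift the corresponding relation of $A''$, and remove the terms of the form (large, small) by the previous case.

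Thus every word with a descent at $j$ is the leading word of a relation at position $j$. By Proposition~\ref{pbw} and a dimension count, the sum of the relations at any set of positions has no leading words other than those with a descent at one of these positions. Filter the bar complex $\bigoplus S_{d_1}\otimes\dots\otimes S_{d_s}$, $d_1+\dots+d_s=d$, by leading words. The associated graded complex is a direct sum over words, and a summand is acyclic unless its word is strictly decreasing. So the homology is concentrated at $s=d$, where it equals $\Lambda^d$, and it has dimension $\binom\nu d$.

The line $\Lambda^\nu$ has leading word $\nu\dots21$ for every $w$. It is therefore isomorphic to a tensor product of translates of flag quotients, one for each letter. This gives its degree. For the last assertion, apply the first description in Sec.~2.3 to the pair $B<A[1]$.
\end{proof}

\section{Quantum Determinant}

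From now on, in the notation $Q=Q(A,B;P)$, the rank $m$ is at least 2 and is invertible in $\K$. In formulas involving finitely many points, we trivialize the fibers of $P$ at these points, in the same way for all bundles.

By \eqref{RLL}, the product $L^{(d)}=L(u_0)\dots L(u_{d-1})$ intertwines the operators $r_A$ and $r_B$. At the points $u_j=w_j$, it maps $\Lambda^m(A)$ to $\Lambda^m(B)\otimes Q_m$. This defines the \emph{quantum determinant}
$$
D\in H^0(E,\cD)\otimes Q_m,\qquad \cD=\Lambda^m(B)\otimes\Lambda^m(A)^{-1},\quad\deg\cD=c .
$$
Let $D_1,\dots,D_c\in Q_m$ be its coefficients in a basis of $H^0(E,\cD)$.

\begin{statement}\label{qdet}
\textup{(a)} On $\Lambda^m(A)_w\otimes A_{w'}$, the operator $\rho_{m,1}$ is the flip times a scalar. This scalar is the same for all stable bundles $A$ of rank $m$. Consequently, the $D_i$ are central.

\textup{(b)} Let $\xi$ be a line bundle with a trivialization of $\xi^m$. Let $T_A\colon A\otimes\xi\to A$ be isomorphisms with $T_A^m=1$. Then $T_A^{\otimes m}$ acts on $\Lambda^m(A)_w$ by a scalar independent of $A$.

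\textup{(c)} If $D(w)$ acts invertibly on a finite-dimensional $Q$-module $M$, then $L(w)\colon A_w\otimes M\to B_w\otimes M$ is bijective.
\end{statement}

\begin{proof}
(a) First let $N>m$. The operator $\rho_{m,1}$ maps $\Lambda^m\otimes A_{m,w'}$ to $A_{0,w'}\otimes\Lambda^m$. Its poles in $w'$ are simple and lie among $w_0,\dots,w_{m-1}$. In the residue at $w_j$, $j\ge1$, the singular factor becomes the identity, and the next factor $r(w_{j-1},w_j)$ kills $R_{j-1}$. So only the pole at $w_0$ remains. At $w'=w_{-1}$, the last factor is $r(w_0,w_{-1})$, and the image lies in $\Lambda^{m+1}=0$.

We obtain a nonzero map $A\otimes P^m\to A\otimes\cO(w_0)\otimes\cO(w_{-1})^{-1}$. The two line bundles are isomorphic and $A$ is simple, so this map is a scalar function $f_A(w')$. Its divisor does not depend on $A$. Hence $\lambda=f_B/f_A$ does not depend on $w'$. By continuity, these conclusions hold for all $P$ with $mP\ne0$.

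Fix $w$ and regard $\lambda$ as a rational function of $P\in E$. It is regular where $mP\ne0$, because $\rho_{m,1}$ is invertible there for generic $w'$. Let $P$ tend to a point $\xi$ with $m\xi=0$. By Proposition~\ref{three}, each factor $r$ has a simple pole in $\mu$, with residue $a\otimes b\mapsto-T_Ab\otimes T_A^{-1}a$. So the leading coefficient of $\rho_{m,1}$ is the flip times the invertible operator $(-1)^m(T_A^{-1})^{\otimes m}\otimes T_A^m$. It follows that $\lambda$ is regular at $\xi$, and that $\lambda(0)=1$. Thus $\lambda=1$ identically. Since $L^{(m+1)}$ intertwines the operators $\rho_{m,1}$, we get $D(w)L(w')=L(w')D(w)$.

(b) The operator $T_A\otimes T_A$ commutes with $r$, so $T_A^{\otimes m}$ acts on the line $\Lambda^m(A)_w$ by a scalar $t_A$. The ratio $t_A/t_B$ is an $m$th root of unity and hence does not depend on $P$. By the computation above, it equals $\lambda(\xi)=1$.

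(c) The line $\Lambda^m(B)_w$ is preserved by the Heisenberg operators. So its contractions with functionals on the last $m-1$ factors fill $B_w$. The definition of $D$ now shows that the image of $L(w)$ contains $B_w\otimes D(w)M$.
\end{proof}

\section{Averaged $L$-Operator}

In this section, the order $N$ of $\mu$ is finite and invertible in $\K$. Let $q\colon E\to\bar E=E/\langle\mu\rangle$ be the quotient map, and let $\Nm$ be the corresponding norm on line bundles and their sections. For a progression $A$, put
$$
F(A)_w=\ker\bigl(\Sigma_N|_{S_N(A)_w}\bigr).
$$
Every map $A_0\boxtimes\dots\boxtimes A_{N-1}\to B_0\boxtimes\dots\boxtimes B_{N-1}$ commuting with the operators $r$ induces a map $F(A)\to F(B)$. We call the induced maps \emph{admissible}. Links give examples.

\begin{statement}\label{frob}
\textup{(a)} $F(A)$ is a bundle of rank $\nu=\rk A$. For $\nu\ge2$, the sequence $0\to F(A')\to F(A)\to F(A'')\to0$ is exact.

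\textup{(b)} Let $A<B$ be progressions with $\chi=1$. As $A$ runs over a dense open set of its type, the images of the maps $F(A)_w\to F(B)_w$ span $F(B)_w$. As $B$ runs over a dense open set of its type, their kernels have zero intersection.

\textup{(c)} Impose on $\bigoplus_dS_d(A)$ the relations $F=0$ in every $N$ consecutive positions. The Hilbert series of the quotient is at most $(1+z+\dots+z^{N-1})^\nu$, coefficientwise.
\end{statement}

\begin{proof}
We prove (a) for rank $s$ and (b) for $\rk A+\rk B=s$ by a joint induction on $s$. For line bundles, $\Sigma_N=0$, and a generic link does not vanish at the points $w_j$. This starts the induction.

Consider (b). If $\rk A<\rk B$, then $A$ has the type of $B'$, and each map is injective by (a). The span of the images contains one subspace $F(B')$. For generic $A$, the composites $A_j\to B_j\to B''_j$ are links. So the span maps onto $F(B'')$, by (b) for the pair of types $B'<B''$. It is therefore all of $F(B)$. If $\rk A>\rk B$, then $B$ has the type of $A''$, and each map is surjective. An element of all the kernels lies in one subspace $F(A')$, and it vanishes by (b) for the pair of types $A'<A''$.

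Consider (a). The first map is injective by \eqref{gr}, and the composite is zero. The links to $A''$ from a generic progression of the type of $A'$ factor through $A$. So the second map is surjective by (b). Exactness now follows from the bound $\dim F(A)_w\le\nu$.

Part (c) follows by induction on $\nu$ from (a) and \eqref{gr}.
\end{proof}

\begin{statement}\label{descent}
Let $O$ be the progression starting from $\cO$. For every progression $A$, there is a stable bundle $\bar A$ on $\bar E$, of the same rank and degree, with $F(A)=q^*\bar A\otimes F(O)$. Admissible maps descend to maps $\bar A\to\bar B$. For a line bundle $\ell$, we have $\overline{A\otimes\ell}=\bar A\otimes\Nm\ell$.
\end{statement}

\begin{proof}
Suppose that $A_j=\ell\otimes O_j$. Then $F(A)\otimes F(O)^{-1}$ has fiber $\bigotimes_j\ell_{w_j}$, so it is $q^*\Nm\ell$. An admissible map between two such progressions comes from a symmetric section on $E^N$. Its restriction to the curve $(w_0,\dots,w_{N-1})$ is invariant under $w\mapsto w+\mu$, and hence it descends.

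For general $A$, apply Proposition~\ref{frob}(b) along chains from line bundles to $A$ and from $A$ to line bundles. We obtain a surjection $\mathcal G_1\to F(A)$ and a fiberwise injection $F(A)\to\mathcal G_2$. Here each $\mathcal G_i$ is a finite sum of bundles $F$ of rank one, and all components of the maps are admissible. The composite descends, and therefore so does its image $F(A)$. An admissible map $F(A)\to F(B)$ descends because the composite $\mathcal G_1(A)\to\mathcal G_2(B)$ does. In particular, the descent does not depend on the choices. It is compatible with tensoring by $\ell$.

We now have exact sequences $0\to\bar A'\to\bar A\to\bar A''\to0$. By induction, the outer terms are stable and $\det\bar A=\Nm\det A_0$. Suppose that one such sequence splits. Take a second one whose quotient is not isomorphic to $\bar A''$. The summand $\bar A''$ maps to zero in that quotient, so it embeds in a stable bundle of smaller slope. This is impossible. Hence $\bar A$ is the unique nonsplit extension of $\bar A''$ by $\bar A'$, which is stable.
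\end{proof}

In $Q=Q(A,B)$, the coefficients of $L^{(N)}$ give admissible maps. We obtain the \emph{averaged $L$-operator}
$$
\cL\in\Hom(\bar A,\bar B)\otimes Q_N .
$$
Let $U\subset Q_N$ be the span of its coefficients.

\begin{statement}\label{U}
The map $\Hom(\bar A,\bar B)^*\to U$ is bijective. The Hilbert series of $Q/(U)$ is at most $(1+z+\dots+z^{N-1})^n$.
\end{statement}

\begin{proof}
We have $Q_N=S_N(X,Y)$ with $X_j=B_j$ and $Y_j=A_j[1]$. Making $X$ a skyscraper, we obtain from Proposition~\ref{frob} a subspace $F\subset Q_N$ of dimension $n$. Since $\dim U\le n$, it suffices to prove that $F\subset U$.

Choose a chain of types $X=W^0<\dots<W^l=Y$ in which some $W^p$ is the type of the skyscrapers $\cO_w$. For $0\le i<l$, consider sequences $W^1_j,\dots,W^{l-1}_j$ of these types, of which the first $i$ are ascending and the others descending. Let $e_j\in V_j$ be the composite of the links $W^0_j\to\dots\to W^l_j$. Let $F_i\subset Q_N$ be the span of all the resulting products $e_0\dots e_{N-1}$.

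By Proposition~\ref{frob}(b), $F_0=F$. For $i=p$, we have $W^p_j=\cO_{w_j}$. The links to the right of $W^p$ give a vector in $F(A)_w$, and those to the left give a functional on $S_N(B)_w$. The product is then a matrix entry of $\cL(w)$. Thus $F_p\subset U$.

It remains to show that $F_{i-1}=F_i$. By \eqref{zero} and \eqref{leib}, composition with links between two ascending sequences, or between two descending sequences, preserves the relations. So the products in $F_{i-1}$ and in $F_i$ come from $S_N(W^{i-1},W^{i+1})$. Make $W^i$ a skyscraper. Then its neighbors become progressions of line bundles, and the product is $L(u_0)\dots L(u_{N-1})$, where $W^i_j=\cO_{u_j}$. By the remark in Sec.~2.3, the order of the points $u_j$ can be reversed. This turns a descending sequence into an ascending one.
\end{proof}

\section{The Center at Points of Finite Order}

Let $P$ have finite order, and suppose that $nN$ is invertible in $\K$. The order of $P$ is $hN$, where $h=\gcd(hN,m)$. The line bundles $\xi=P^N$ on $E$ and $\Nm P$ on $\bar E$ both have order $h$. Fix a trivialization of $\xi^h$. For each stable bundle $A$ of rank $m$, fix an isomorphism $T_A\colon A\otimes\xi\to A$ with $T_A^h=1$. The formula $L\mapsto T_BLT_A^{-1}$ defines an automorphism $\sigma$ of $Q$ with $\sigma^h=1$. Let $Z$ be the center of $Q$.

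If $h=1$, then $\sigma$, the operator $\phi$ below, and the group $G$ are trivial, and $\wt Q=Q$. Only this case is used in Sec.~7.

\subsection{Commutation relations}

\begin{statement}\label{comm}
There are isomorphisms $\phi_A\colon\bar A\to\bar A\otimes\Nm P$ such that the operator $\phi$ on $U$ given by $\cL\mapsto\phi_B\cL\phi_A^{-1}$ satisfies
\begin{equation}\label{xy}
xy=\phi(y)\,\sigma(x),\qquad x\in Q_1,\quad y\in U .
\end{equation}
We have $\phi^h=1$ and $\sigma|_U=\phi^{-N}$. The operators $\phi$ and $\sigma|_{Q_1}$ have order exactly $h$ modulo scalars. The algebra $Q$ is finite over $Z$, and it is a domain and a maximal order.
\end{statement}

\begin{proof}
The operator $\rho_{N,1}$ induces a map $F(A)_w\otimes A_{N,w'}\to A_{0,w'}\otimes F(A\otimes P)_w$. We show that this map has no poles. In the residue at $w'=w_j$, $j<N-1$, the factor preceding the singular one is $r(w_{j+1},w_j)$. Its image consists of relations, and the later factors do not act on it. So this residue is zero. The residue at $w_{N-1}$ is $\rho_{N-1,1}\otimes1$. It vanishes on $F(A)$ modulo relations, because $\Sigma_N=(1\otimes\Sigma_{N-1})\rho_{N-1,1}$ and $\Sigma_{N-1}$ is injective on $S_{N-1}$.

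Since $\Hom(A_N,A_0)$ is spanned by $T_A$, the map is the flip times $\phi_A\otimes T_A$, for a map $\phi_A\colon F(A)\to F(A\otimes P)$. By \eqref{cross}, the restriction of $\phi_A$ to each $F(A')$ is a nonzero admissible map. These subbundles span $F(A)$, so $\phi_A$ descends to $\bar E$. By stability it is an isomorphism. Since $L^{(N+1)}$ intertwines the operators $\rho_{N,1}$, we obtain \eqref{xy}.

On $F(A)_w\otimes\Lambda^m(A)_{w'}$, the operator $\rho_{N,m}$ is the flip times $\phi_A^m\otimes T_A^{\otimes m}$. By Propositions~\ref{ybe}(c) and~\ref{qdet}(a), it is also the flip times a scalar independent of $A$. By Proposition~\ref{qdet}(b), it follows that $\phi^m=1$.

Choose a basis $y_1,\dots,y_n$ of $U$ consisting of eigenvectors of $\phi$. By \eqref{xy}, each $y_i$ is normal and $y_i^m$ is central. The ideal $(U)$ is nilpotent modulo the $y_i^m$, and it has finite codimension by Proposition~\ref{U}. So $Q$ is a finite module over $\K[y_1^m,\dots,y_n^m]$. A connected graded noetherian PI algebra of finite global dimension is a domain and a maximal order \cite{SZ}. This applies to $Q$ by Proposition~\ref{koszul}.

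Let $\phi(y)=\epsilon y$. Then \eqref{xy} gives $y\cdot y=\epsilon^Ny\,\sigma(y)$, so $\sigma(y)=\epsilon^{-N}y$. Thus $\epsilon^{hN}=\epsilon^m=1$, and hence $\epsilon^h=1$.

For $0<j<h$, the operator $\sigma^j$ on $Q_1=\Hom(B,A[1])$ is induced by tensoring with $\xi^j$. This is a nontrivial autoequivalence that fixes all objects of both types. When $B$ is made a skyscraper, it becomes tensoring with a nontrivial line bundle, and $\sigma^j$ becomes a Heisenberg operator of trace zero. So $\sigma^j$ is not a scalar. The same argument on $\bar E$ applies to $\phi^j$.
\end{proof}

Let $\zeta$ be a primitive $h$th root of unity. Let $\wt Q=\bigoplus_{0\le a,b<h}Q\,s^at^b$ be the crossed product with $\deg s=\deg t=0$ and relations
$$
s^h=t^h=1,\quad st=\zeta^Nts,\quad sx=\sigma(x)s,\quad tx=\zeta xt\qquad(x\in Q_1).
$$
For $y\in U$ with $\phi(y)=\zeta^jy$, put $\tilde y=yst^j$, and extend this by linearity. By Proposition~\ref{comm}, the elements $\tilde y$ are central in $\wt Q$. They are the coefficients of a matrix $\wt\cL$. On the eigenspace $t=\zeta^i$ of any module,
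\begin{equation}\label{Ltilde}
\wt\cL=\phi_B^i\,\cL\,\phi_A^{-i}\,s .
\end{equation}
The group $G=(\Z/h\Z)^2$ acts on $\wt Q$ by multiplying $s$ and $t$ by powers of $\zeta$, and $\wt Q^G=Q$. Its generators act on $\wt\cL$ by $\zeta$ and by $\phi$. Let $\wt Z$ be the center of $\wt Q$, and let $Z_0\subset\wt Z$ be the subalgebra generated by the $\tilde y$.

\begin{statement}\label{order}
The algebra $Z_0$ is the ring of polynomial functions on $\Hom(\bar A,\bar B)$. The $Z_0$-module $\wt Q$ is free, and its homogeneous basis has generating function $h^2(1+z+\dots+z^{N-1})^n$. The algebra $\wt Q$ is prime, $\wt Z$ is a normal domain, and $Z=\wt Z^G$.
\end{statement}

\begin{proof}
By Proposition~\ref{U}, $\wt Q$ is a quotient of a free module with the stated generating function over a polynomial ring in $n$ variables of degree $N$. Both have Hilbert series $h^2(1-z)^{-n}$. This proves the first two assertions.

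An element of $Z$ commutes with $y$ and with $\tilde y$. So it commutes with $st^j$ for every eigenvalue $\zeta^j$ of $\phi$. Since $\phi$ has order $h$ modulo scalars, it commutes with $s$ and $t$. Thus $Z=\wt Z^G$.

By Maschke's theorem, $\wt Q\otimes_Z\Frac Z$ is semisimple. The integral closure of $Z$ in its center is stable under $G$. It is therefore spanned by elements $as^it^j$ with $a\in\Frac Q$. For such an element, $aQ=Qa$. Also $a^h\in Z$, because $Z$ is normal. So $Q[a]$ is an order, and $a\in Q$ by maximality. Hence $\wt Z$ is a product of normal domains. Its component of degree zero is $\K$, since no nontrivial monomial in $s,t$ commutes with $Q_1$. So $\wt Z$ is a domain, and $\wt Q$ is prime.
\end{proof}

\subsection{The norm relation}

Let $A$, $B$, $C$ be stable bundles of rank $m$ and increasing degrees. We mark the objects belonging to $Q(B,C)$ by a prime. By \eqref{RLL}, the formula $L\mapsto L'L$ defines a homomorphism $Q(A,C)\to Q(B,C)\otimes Q(A,B)$. It takes $D$ to $D'\otimes D$ and $\cL$ to $\cL'\cL$.

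Let $e\in\wt Q(B,C)\otimes\wt Q(A,B)$ be the idempotent that projects onto the subspace where $t\otimes1=1\otimes t$. The formulas $s\mapsto s\otimes s$ and $t\mapsto t\otimes1$ extend our map to a \emph{coproduct}
\begin{equation}\label{cop}
\wt Q(A,C)\to e\bigl(\wt Q(B,C)\otimes\wt Q(A,B)\bigr)e .
\end{equation}
By \eqref{Ltilde}, it takes $\wt\cL$ to $\wt\cL'\wt\cL\,e$.

Given $A$ and $B$, we always take $C=A\otimes\ell$ for a line bundle $\ell$. We choose $\ell$ so that $\deg\ell\ge3$ and $c'=\deg C-\deg B\ge2$, and so that both numbers are invertible in $\K$. The preceding results then apply to all three pairs of bundles.

\begin{statement}\label{norm}
There is an isomorphism $\Nm\cD\cong\det\bar B\otimes\det\bar A^{-1}$ under which
$$
\det\wt\cL=\Nm D,\qquad\text{where}\quad\Nm D(w)=D(w_0)D(w_1)\dots D(w_{N-1}).
$$
\end{statement}

\begin{proof}
First consider the pair $(A,C)$. Here $D\ne0$, because the scalar operators $L(w)=f(w)$, $f\in H^0(\ell)$, satisfy \eqref{RLL}.

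We have $\bar C=\bar A\otimes\Nm\ell$, so $\Hom(\bar A,\bar C)$ maps onto the space of matrices at each point. Hence $\delta_w=\det\wt\cL(w)$ is an irreducible element of $Z_0$. Scalar maps show that distinct points of $\bar E$ give distinct hypersurfaces $\delta_w=0$. The degree of $\wt Z$ over $Z_0$ divides $h^2N^n$, so this extension is separable. For all but finitely many $w$, it is therefore unramified along $\delta_w=0$. Since $\wt Z$ is normal, the ideal $\delta_w\wt Z$ is then radical.

Take a point of $\Spec\wt Z$ at which $\Nm D(w)\ne0$, and a simple module $M$ over this point. By Proposition~\ref{qdet}(c), all the operators $L(w_j)$ are bijective on $M$. So the map $S_N(A)_w\otimes M\to S_N(C)_w\otimes M$ is surjective, hence bijective. Its restriction $\cL(w)$ is injective. By \eqref{Ltilde}, so is $\wt\cL(w)$, and thus $\delta_w\ne0$ at our point. It follows that $\delta_w$ divides $\Nm D(w)$ for almost all $w$. Both elements have degree $mN$. Hence $\Nm D=\lambda_{AC}\det\wt\cL$, where $\lambda_{AC}$ is a nonzero rational section of a line bundle of degree zero on $\bar E$.

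Now apply \eqref{cop}. The tensor product is torsion-free over the domain $\wt Z'\otimes\wt Z$, so the factor $e$ can be canceled. We obtain
$$
\Nm D'\otimes\Nm D=\lambda_{AC}\,\det\wt\cL'\otimes\det\wt\cL .
$$
The right-hand side is nonzero by Proposition~\ref{det}. So the same proportionality holds for the other two pairs, with $\lambda_{BC}\lambda_{AB}=\lambda_{AC}$. When the degrees of the two bundles differ by at least 2, Proposition~\ref{det} gives $\det\wt\cL(w)\ne0$ for every $w$. Then $\lambda$ is regular, and hence nowhere zero. This applies to $\lambda_{AC}$ and $\lambda_{BC}$, so $\lambda_{AB}$ is also regular and nowhere zero.
\end{proof}

\subsection{Description of the center}

Put
$$
\cZ=\bigl\{(f,d)\in\Hom(\bar A,\bar B)\times H^0(E,\cD);\ \det f=\Nm d\bigr\}.
$$
We give the coordinates of $f$ degree $N$ and those of $d$ degree $m$.

\begin{statement}\label{finite}
The scheme $\cZ$ is a normal irreducible complete intersection. The substitution $f=\wt\cL$, $d=D$ gives isomorphisms
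$$
\wt Z\cong\K[\cZ],\qquad Z\cong\K[\cZ]^G .
$$
The generators of $G$ fix $d$ and act by $f\mapsto\zeta f$ and $f\mapsto\phi_Bf\phi_A^{-1}$. Over the smooth locus of $\cZ$, the algebra $\wt Q$ is Azumaya of degree $hN^{(n-c)/2}$.
\end{statement}

\begin{proof}
The map $\Nm$ is a homogeneous map of degree $N$ between $c$-dimensional spaces, and it vanishes only at zero. So it is finite and flat. Hence $Z_1=\K[\cZ]$ is a complete intersection, free of rank $N^c$ over $Z_0$. Its fiber over the origin has socle in degree $cm(N-1)=n(N-1)$. By Proposition~\ref{det}, $\cZ$ is smooth outside the preimage of $H^s$, which has codimension at least 2. So $\cZ$ is normal. Being a cone, it is irreducible. Proposition~\ref{norm} gives a homomorphism $Z_1\to\wt Z$. It is injective, since $Z_1$ is a domain finite over $Z_0$. We must prove that it is surjective.

The rank of $\wt Q$ over $Z_1$ is $h^2N^{n-c}$, which is nonzero in $\K$. Since $\wt Q$ is prime, the trace form of the regular representation gives an injective map of degree zero
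$$
\wt Q\to\Hom_{Z_1}(\wt Q,Z_1).
$$
By duality for complete intersections, the target is $\Hom_{Z_0}(\wt Q,Z_0)$ with degrees raised by $n(N-1)$. The generating function in Proposition~\ref{order} is palindromic of degree $n(N-1)$. So the source and the target have the same Hilbert series, and the map is bijective.

The module $\wt Q$ is maximal Cohen--Macaulay, so it is locally free over the smooth locus $\cZ^\circ$. Its fibers there have nondegenerate trace forms and are semisimple. Thus, over $\cZ^\circ$, the algebra $\wt Q$ is separable: it is Azumaya over $\wt Z$, and $\wt Z$ is finite \'etale over $Z_1$.

Consider the pair $(A,C)$. By Proposition~\ref{det}, the complement of $\cZ^\circ$ has codimension at least 3. On a complete intersection, finite \'etale covers extend across closed subsets of codimension at least 3 \cite[Exp.~X, 3.3, 3.4]{SGA}. The extension is normal, so it is $\Spec\wt Z$. Its fiber over the vertex is \'etale and local, hence a single reduced point. By Nakayama's lemma, $\wt Z=Z_1$ for this pair.

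Return to the pair $(A,B)$. Let $g$ and $g'$ be the degrees of $\wt Z$ over $Z_1$ for the pairs $(A,B)$ and $(B,C)$. By Proposition~\ref{det}, we can choose $f\colon\bar A\to\bar B$ and $f'\colon\bar B\to\bar C$ such that $\det(f'f)$ has only simple zeros. Let $M$ and $M'$ be simple modules on which $\wt\cL=f$ and $\wt\cL'=f'$. The dimension of a simple module is at most the PI degree, so
$$
\dim M\le hN^{c(m-1)/2}/\sqrt g,\qquad\dim M'\le hN^{c'(m-1)/2}/\sqrt{g'}.
$$
By Propositions~\ref{norm} and~\ref{qdet}(c), $L(w)$ is bijective on $M$ for generic $w$. So the $h$ eigenspaces of $t$ in $M$ have equal dimensions. The $\wt Q(A,C)$-module $e(M'\otimes M)$ therefore has dimension $\dim M\dim M'/h$. It lies over a smooth point, because $f'f\notin H^s$. By the case already proved,
$$
\dim M\dim M'/h\ge hN^{(c+c')(m-1)/2}.
$$
Hence $g=g'=1$. Since $Z_1$ is normal, $\wt Z=Z_1$. The description of $Z$ follows from Proposition~\ref{order}.
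\end{proof}

\section{The Center at Points of Infinite Order}

\begin{statement}\label{infinite}
Let $\K=\C$, and let $P$ have infinite order. Then $Q=Q(A,B;P)$ is a domain, and $D_1,\dots,D_c$ are algebraically independent. The center of $Q$ is $\C[D_1,\dots,D_c]$, and $Q$ is a free module over it. The center of the division ring $\Frac Q$ is $\C(D_1,\dots,D_c)$.
\end{statement}

\begin{proof}
Fix a prime $l$ that does not divide $n$. Choose a finitely generated ring $R\subset\C$, containing $1/(6nl)$, over which $E$, $A$, $B$, $P$, and the operators $r$ are defined. After localizing $R$, we may assume that in every geometric fiber $A$ and $B$ are stable and $\mu\ne0$. The dimensions in Propositions~\ref{pbw} and~\ref{koszul} do not depend on the field. So we may also assume that the constructions of $Q$ and $D$ commute with passage to the fibers.

Call a closed point of $\Spec R$ \emph{good} if the order of $P$ there is a power of $l$. We show that good points exist. By N\'eron's specialization theorem, there is a homomorphism from $R$ to a ring of $S$-integers of a number field under which $P$ still has infinite order. By Siegel's theorem, only finitely many of the points $l^jP$ are $S$-integral. (See \cite{Se} for both theorems.) So some $l^jP$ reduces to zero at a prime outside $S$. The same argument applies to every localization of $R$. Hence the good points at which $N$ exceeds any given bound are dense.

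Let $Q_s$ be the geometric fiber at a good point, and let $\K$ now denote its ground field. There $h=1$, and Proposition~\ref{finite} gives $Z(Q_s)=\K[\cZ]$. In degrees less than $N$, this ring coincides with $\K[D]=\K[D_1,\dots,D_c]$. By Proposition~\ref{det}, $\K[\cZ]$ is flat over $\K[D]$. Since $Q_s$ is maximal Cohen--Macaulay, the $D_i$ form a regular sequence in $Q_s$.

By semicontinuity, the Hilbert series of $Q/(D_1,\dots,D_c)$ is at most $(1-z^m)^c(1-z)^{-n}$. The Hilbert series of $Q$ is $(1-z)^{-n}$. It follows that the $D_i$ are algebraically independent and that $Q$ is free over $\C[D]$. The component of degree $j$ of the center is the kernel of a linear map $Q_j\to\Hom(Q_1,Q_{j+1})$. Taking a good point with $N>j$, we see that its dimension is at most $\dim\C[D]_j$. So the center is $\C[D]$. The algebra $Q$ is a domain, because an equation $ab=0$ with $a,b\ne0$ would persist at some good point. Having polynomial growth, it is an Ore domain.

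It remains to find the center of $\Frac Q$. Let $\mathcal Q$ be obtained from $Q$ by inverting all nonzero homogeneous elements. Every nonzero ideal of $\mathcal Q$ contains a nonzero central element: take an element with the fewest homogeneous components, and normalize one component to be 1. Applying this to the ideal of denominators of a central fraction, we reduce to the case of a homogeneous central fraction $f=ab^{-1}$, with $a,b\in Q$ homogeneous and nonzero.

The centrality of $f$ is expressed by the equations $ab=ba$ and $axb=bxa$ for $x\in Q_1$. Enlarge $R$ so that $a$ and $b$ are defined over it and are nonzero in every fiber. Take a good point with $N>m^c\deg b$. There $f$ is a rational function on $\cZ$.

For a finitely generated graded $\K[\cZ]$-module $M$ of dimension at most $n-1$, with Hilbert series $H_M$, put $\mult M=\lim_{z\to1}(1-z)^{n-1}H_M(z)$. Then $\mult(Q_s/bQ_s)=\deg b$. Suppose that $f$ has a pole of order $j_{\mathfrak p}$ along a prime divisor $\mathfrak p$. Then $b\in\mathfrak p^{j_{\mathfrak p}}(Q_s)_{\mathfrak p}$. Since $Q_s$ has rank $N^{n-c}$ over its center,
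$$
\deg b\ge N^{n-c}\sum_{\mathfrak p}j_{\mathfrak p}\mult(\K[\cZ]/\mathfrak p).
$$

If $\mathfrak p\cap\K[D]=0$, then $\K[\cZ]/\mathfrak p$ contains a polynomial ring over $\K[D]$ in $n-c-1$ variables of degree $N$. This gives $\deg b\ge N/m^c$, contrary to our choice. So, by flatness, $\mathfrak p\cap\K[D]$ is generated by a homogeneous polynomial $v_{\mathfrak p}\ne0$. Then $\K[\cZ]/\mathfrak p$ contains a polynomial ring over $\K[D]/(v_{\mathfrak p})$ in $n-c$ variables of degree $N$. Therefore
$$
\sum_{\mathfrak p}j_{\mathfrak p}\deg v_{\mathfrak p}\le m^c\deg b ,
$$
where all degrees are taken in $Q_s$. By normality, $f\prod v_{\mathfrak p}^{j_{\mathfrak p}}$ is regular on $\cZ$.

Thus the linear equation $va=bu$, in homogeneous unknowns $v\in\K[D]$ of degree $m^c\deg b$ and $u\in Q_s$, has a nonzero solution. This holds at a dense set of points of $\Spec R$, and hence it holds over $\C$. For such a solution, $v\ne0$, and $u=vf$ is central in $Q$. So $f\in\C(D_1,\dots,D_c)$.
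\end{proof}

\begin{remarks}
1. For $Q_{3,1}$ we have $c=1$ and $m=3$. If $h=1$, Proposition~\ref{finite} gives one relation, which expresses $D_1^N$ as a cubic in three elements of degree $N$. For $Q_{4,1}$ we have $c=m=2$, and the coefficients of $\det f$ span a pencil of quadrics. These are the forms of the relations found in \cite{ST}.

2. If $\gcd(n,k+1)=1$, as for $Q_{5,2}$, the center at every point of infinite order is generated by a single element of degree $n$. It is the quantum determinant of an $n\times n$ matrix of linear forms in the generators. For $Q_{8,3}$ we have $c=4$ and $m=2$, and the center at such a point is a polynomial ring in four quadratic elements.
\end{remarks}

\begin{thebibliography}{99}

\bibitem{ATV} M. Artin, J. Tate, and M. Van den Bergh, Modules over regular algebras of dimension 3, Invent. Math. 106 (1991).

\bibitem{At} M. F. Atiyah, Vector bundles over an elliptic curve, Proc. London Math. Soc. (3) 7 (1957).

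\bibitem{Be} A. A. Belavin, Dynamical symmetry of integrable quantum systems, Nuclear Phys. B 180 (1981).

\bibitem{Ch} I. V. Cherednik, Some finite-dimensional representations of generalized Sklyanin algebras, Funct. Anal. Appl. 19 (1985).

\bibitem{CKS1} A. Chirvasitu, R. Kanda, and S. P. Smith, Feigin and Odesskii's elliptic algebras, arXiv:1812.09550.

\bibitem{CKS2} A. Chirvasitu, R. Kanda, and S. P. Smith, Elliptic R-matrices and Feigin and Odesskii's elliptic algebras, arXiv:2006.12283.

\bibitem{DKP} C. De Concini, V. G. Kac, and C. Procesi, Quantum coadjoint action, J. Amer. Math. Soc. 5 (1992).

\bibitem{DL} K. De Laet, Character series and Sklyanin algebras at points of order 2, arXiv:1412.7001.

\bibitem{FO} B. L. Feigin and A. V. Odesskii, Vector bundles on elliptic curve and Sklyanin algebras, arXiv:q-alg/9509021.

\bibitem{SGA} A. Grothendieck, Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2), North-Holland, 1968.

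\bibitem{HM} J. C. Hurtubise and E. Markman, Surfaces and the Sklyanin bracket, Comm. Math. Phys. 230 (2002).

\bibitem{KS} P. P. Kulish and E. K. Sklyanin, Quantum spectral transform method. Recent developments, Lecture Notes in Phys. 151, Springer, 1982.

\bibitem{LS} T. Levasseur and S. P. Smith, Modules over the 4-dimensional Sklyanin algebra, Bull. Soc. Math. France 121 (1993).

\bibitem{Oda} T. Oda, Vector bundles on an elliptic curve, Nagoya Math. J. 43 (1971).

\bibitem{Od} A. V. Odesskii, Belavin elliptic $R$-matrices and exchange algebras, Funct. Anal. Appl. 36 (2002).

\bibitem{Surv} A. V. Odesskii, Elliptic algebras, Russian Math. Surveys 57 (2002); arXiv:math/0303021.

\bibitem{OF89} A. V. Odesskii and B. L. Feigin, Sklyanin elliptic algebras, Funct. Anal. Appl. 23 (1989).

\bibitem{OF95} A. V. Odesskii and B. L. Feigin, Elliptic Sklyanin algebras. The case of points of finite order, Funct. Anal. Appl. 29 (1995).

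\bibitem{Po} A. Polishchuk, Classical Yang--Baxter equation and the $A_\infty$-constraint, Adv. Math. 168 (2002).

\bibitem{Pbook} A. Polishchuk, Abelian Varieties, Theta Functions and the Fourier Transform, Cambridge University Press, 2003.

\bibitem{Pr} S. B. Priddy, Koszul resolutions, Trans. Amer. Math. Soc. 152 (1970).

\bibitem{Se} J.-P. Serre, Lectures on the Mordell--Weil Theorem, Vieweg, 1989.

\bibitem{Sk} E. K. Sklyanin, Some algebraic structures connected with the Yang--Baxter equation, Funct. Anal. Appl. 16 (1982).

\bibitem{ST} S. P. Smith and J. Tate, The center of the 3-dimensional and 4-dimensional Sklyanin algebras, K-Theory 8 (1994).

\bibitem{SZ} J. T. Stafford and J. J. Zhang, Homological properties of (graded) Noetherian PI rings, J. Algebra 168 (1994).

\bibitem{Ta} V. O. Tarasov, Cyclic monodromy matrices for $sl(n)$ trigonometric $R$-matrices, Comm. Math. Phys. 158 (1993).

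\bibitem{TV} J. Tate and M. Van den Bergh, Homological properties of Sklyanin algebras, Invent. Math. 124 (1996).

\end{thebibliography}
\end{document}
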